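\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\mg}{\mathfrak g}
\newcommand{\Tp}{T_{\mathrm{poly}}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\dd}{\mathrm d}
\newcommand{\Lie}{\mathrm L}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\title{Cap-Products and Deformation Quantization\\ of Rational Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we extend Kontsevich's quantization theorem to singular varieties: every Poisson bracket on an affine complex variety with rational singularities admits a deformation quantization. The main step states that all polyvector fields on a normal variety lift to its minimal model. We prove it by letting them act on differential forms by cap-product. We also construct a finitely generated Poisson algebra without zero divisors which admits no quantization.

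\medskip\noindent
{\it 2020 Mathematics Subject Classification:} 53D55; 17B63; 14B05; 14E30
\end{abstract}

\section{Introduction}

M.~Kontsevich proved in \cite{K} that every Poisson manifold can be quantized. His theorem holds for smooth algebraic varieties as well, provided that, on a non-affine variety, one allows the quantization to be an algebroid rather than a sheaf of algebras \cite{K2,Ye}. It does not hold for all Poisson algebras: O.~Mathieu \cite{Ma} found finite-dimensional ones, with nilpotent elements, which have no quantization. Between these two results lies the problem of quantizing singular Poisson varieties. The usual remedy of passing to a free resolution does not settle it, because the resolution has in general infinitely many generators, and the graphs with oriented cycles in Kontsevich's formula then diverge.

Positive answers are known for three classes of singularities. M.~Filip \cite{Fi} treated affine toric varieties. T.~Braden, N.~Proudfoot and B.~Webster \cite{BPW} and I.~Losev \cite{Lo} quantized conical symplectic singularities, by taking global sections of a quantization of a terminal model. J.~Pridham \cite{Pr} treated local complete intersections. To the best of our knowledge, there was no existence theorem for a class as large as that of rational, or even of canonical, singularities, and no counterexample among integral domains.

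We follow the route of \cite{BPW,Lo}. Its first step, for an arbitrary Poisson bracket, is an obstacle: a symplectic form can be pulled back to a birational model, whereas a bivector field usually acquires poles there. This already happens for blow-ups of smooth varieties, see \cite{Po,Fu} and the recent work \cite{LMPZ} in dimension three.

The way around resembles the ``compatibility with cap-products'' of D.~Calaque and C.A.~Rossi \cite{CR}. They consider the map $\mathcal U$ on cohomology and the map $\mathcal S$ on homology given by the formality theorems of Kontsevich and B.~Shoikhet \cite{Sh}, and show that the two are tied by the identity
\[
\alpha\cap\mathcal S(c)=\mathcal S(\mathcal U(\alpha)\cap c).
\]
In our setting an identity of the same shape characterizes the map on cohomology. For a birational morphism the map on homology is the pull-back of forms, and its regularity can be decided by the extension criterion of S.~Kebekus and C.~Schnell \cite{KS}. A polyvector field is then recovered from its cap-product with a top form. Minimal models are the models on which there are enough top forms, once roots of pluricanonical forms are admitted.

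Our aim is to deduce from this that all affine Poisson varieties with rational singularities can be quantized. Toric and symplectic singularities are rational, so the existence statements of \cite{Fi,BPW,Lo} are special cases. The theorem of \cite{Pr} is not: it is an ingredient, which we apply to hypersurface singularities and their finite quotients.

The plan is the following. Section~\ref{s-main} contains the statements. In Section~\ref{s-mm} we collect what we need about minimal models and about two coverings attached to them. In Section~\ref{s-ext} we recall the criterion of Kebekus and Schnell and adapt it to generically finite morphisms. The central Section~\ref{s-cap} contains the lifting of polyvector fields and the proof of the quantization theorem. In Section~\ref{s-ex} we turn Mathieu's example into an integral domain, which shows that the hypothesis on the singularities cannot simply be dropped.

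\section{The main result}\label{s-main}

All varieties are irreducible and defined over $\C$. A \emph{quantization} of a Poisson algebra $R$ is a flat and $\hbar$-adically complete associative $\C[\![\hbar]\!]$-algebra $A$, together with an isomorphism $A/\hbar A\cong R$, such that $\hbar^{-1}(ab-ba)$ reduces modulo $\hbar$ to the Poisson bracket of the reductions of $a$ and $b$.

An \emph{algebroid quantization} of a Poisson variety, or of a Poisson Deligne--Mumford stack, is a compatible system of stacks $\mathfrak A_k$ of $\C[\hbar]/(\hbar^k)$-linear categories, $k\geq1$, with the following properties. Each $\mathfrak A_k$ has objects locally, and any two objects are locally isomorphic. The stack $\mathfrak A_1$ is the stack of line bundles. The endomorphism sheaves of objects are flat deformations of $\cO$ whose commutators induce the given bracket.

We shall use the following known result.

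\begin{theorem}[Pridham]\label{t-pr}
Let $\cY$ be a separated Deligne--Mumford stack of finite type over $\C$ which is \'etale locally a complete intersection. Then every Poisson structure on $\cY$ admits an algebroid quantization on the \'etale site of $\cY$.
\end{theorem}

This is the underived case of the main theorem of \cite{Pr}, which applies to all derived stacks with perfect cotangent complex. For smooth varieties it goes back to \cite{K2,Ye}.

A normal variety $X$ has \emph{rational singularities} if $R^ir_*\cO_{\widetilde X}=0$ for all $i>0$, where $r\colon\widetilde X\to X$ is any resolution. Our main result needs only two of these vanishings.

\begin{theorem}\label{t-main}
Let $X$ be a normal quasi-projective Poisson variety such that
\begin{equation}\label{e-van}
R^1r_*\cO_{\widetilde X}=R^2r_*\cO_{\widetilde X}=0 .
\end{equation}
\begin{itemize}\itemsep=0pt
\item[$i)$] If $X$ is affine, the Poisson algebra $\cO(X)$ admits a quantization.
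\item[$ii)$] In general, $X$ admits an algebroid quantization on its Zariski site.
\end{itemize}
In particular, these conclusions hold if $X$ has rational singularities.
\end{theorem}

Log terminal singularities are rational \cite[Theorem 5.22]{KM}. So are the quotients of rational singularities by reductive groups \cite{Bo}. We therefore get the following.

\begin{corollary}
Every Poisson bracket admits a quantization on each of the following algebras:
\begin{itemize}\itemsep=0pt
\item[$i)$] the algebra of functions on an affine variety with log terminal singularities;
\item[$ii)$] the algebra of invariants $\cO(M)^G$, where $G$ is a reductive group acting on a smooth affine variety $M$.
\end{itemize}
\end{corollary}

In $ii)$ the bracket is not required to come from a bracket on $M$.

For a normal variety $X$ we put
\[
\Tp^k(X)=\Gamma(X_\reg,\wedge^kT).
\]
By normality, these are the skew-symmetric multiderivations of $\cO_X$ with $k$ arguments. They act on forms by contraction, which we write $\tau\cap c$. The Lie derivative along a vector field $v$ is denoted by $\Lie_v$.

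A proper birational morphism $p\colon Y\to X$ of normal varieties is an isomorphism over the complement of a subset of codimension at least $2$ in $X$. Hence it induces an injection $\Tp^\bullet(Y)\to\Tp^\bullet(X)$. This injection is usually not surjective: the bivector $\partial_x\wedge\partial_y$ has a pole on the blow-up of a point of the plane. Theorem~\ref{t-main} rests on the next result, in which nothing is assumed about the singularities beyond normality.

\begin{theorem}\label{t-lift}
Let $X$ be a normal quasi-projective variety, and let $p\colon Y\to X$ be the minimal model of Proposition~\ref{p-mm}. Then $\Tp^\bullet(Y)=\Tp^\bullet(X)$. In other words, for every $\tau\in\Tp^k(X)$ there is a unique $\widetilde\tau\in\Tp^k(Y)$ such that
\[
\widetilde\tau\cap p^*c=p^*(\tau\cap c)
\]
for all rational forms $c$ on $X$. In particular, every Poisson structure on $X$ lifts to $Y$.
\end{theorem}

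Finally, we prove the following negative result.

\begin{theorem}\label{t-ex}
There is a finitely generated Poisson algebra which is an integral domain and has no quantization. Its spectrum has exactly one singular point, and its normalization is $\C^7$.
\end{theorem}

\section{Minimal models and their coverings}\label{s-mm}

From now on $d=\dim X$. We assume $d\geq2$, since otherwise $X$ is smooth and its bracket is zero. Our reference for the singularities of the minimal model program is \cite{KM}.

\subsection{Minimal models over a normal variety}

\begin{proposition}\label{p-mm}
For every normal quasi-projective variety $X$ there is a projective birational morphism $p\colon Y\to X$ with the following properties:
\begin{itemize}\itemsep=0pt
\item[$i)$] $Y$ has terminal singularities;
\item[$ii)$] for some $m\geq2$, the divisor $mK_Y$ is Cartier and relatively generated over $X$;
\item[$iii)$] every vector field on an open subset $U\subset X$ lifts to $p^{-1}(U)$;
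\item[$iv)$] $Y$ is Cohen--Macaulay, and $R^ip_*\cO_Y\cong R^ir_*\cO_{\widetilde X}$ for all $i$.
\end{itemize}
\end{proposition}

\begin{proof}
We take for $r\colon\widetilde X\to X$ the functorial resolution. All local vector fields on $X$ lift to it \cite[Corollary 4.7]{GKK}. Since $r$ is birational, $K_{\widetilde X}$ is big over $X$. By \cite{BCHM}, a minimal model program for $\widetilde X$ over $X$ ends with a terminal variety $Y$ such that $K_Y$ is nef over $X$. The relative base point free theorem \cite[Theorem 3.24]{KM} gives $ii)$.

The map $\widetilde X\dashrightarrow Y$ extracts no divisor. Hence a vector field as in $iii)$ is regular in codimension $1$ on $p^{-1}(U)$, and so it is regular by normality.

Terminal singularities are rational, and therefore Cohen--Macaulay \cite[Theorems 5.10 and 5.22]{KM}. Computing on a resolution of $Y$ gives $iv)$.
\end{proof}

Properties $i)$--$iv)$ are all that we use, and they persist when $X$ is replaced by an open subset.

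\subsection{The canonical covering stack}\label{ss-stack}

We consider the stack
\[
\cY=\Big[\Spec_Y\Big(\bigoplus_{j\in\mathbb Z}\cO_Y(jK_Y)\Big)\Big/\mathbb G_m\Big],
\]
see \cite{AH}. It is a separated Deligne--Mumford stack with coarse space $Y$, and $\cY\to Y$ is an isomorphism over $Y_\reg$. Locally on $Y$ it has the form $[V/\mu_n]$, where $V$ is an index-one cover. The varieties $V$ are terminal and Gorenstein \cite[Corollary 5.21]{KM}.

\begin{lemma}\label{l-lci}
There is a closed subset $W\subset Y$ of codimension at least $4$ such that the part $\cY^\circ$ of $\cY$ lying over $Y\setminus W$ is \'etale locally a complete intersection.
\end{lemma}

\begin{proof}
Terminal surfaces are smooth, so we may assume $d\geq3$. Let $V$ be an affine index-one cover. Let $N\subset V$ be the closed set of points at which $V$ is not a complete intersection, and suppose that $\dim N\geq d-3$.

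The intersection $V'$ of $V$ with $d-3$ general hyperplanes then contains a point $x\in N$. It is a Gorenstein threefold, and it is terminal by \cite[Lemma 5.17]{KM}. By Reid's theorem \cite[Corollary 5.38]{KM}, the embedding dimension of $V'$ at $x$ is at most $4$. Hence that of $V$ is at most $d+1$. Thus $V$ is a hypersurface at $x$, a contradiction.

So $N$ has codimension at least $4$, and we take for $W$ the union of the images of the sets $N$.
\end{proof}

\subsection{A root of a pluricanonical form}\label{ss-root}

Suppose that $X$ is affine. Then $mK_Y$ is generated by finitely many global sections. Let $s$ be a general linear combination of them, and let $D$ be its divisor, which may be zero. By Bertini's theorem in the form of \cite[Lemma 5.17]{KM}, we have:
\begin{itemize}\itemsep=0pt
\item[$i)$] $D$ contains no $p$-exceptional divisor;
\item[$ii)$] the pair $(Y,\Delta)$, where $\Delta=(1-1/m)D$, is Kawamata log terminal. That is, all its discrepancies $a(E;Y,\Delta)$ are greater than $-1$.
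\end{itemize}

Let $F=\C(X)$. Write $s=g\,\omega_0^{\otimes m}$, with $g\in F$ and $\omega_0$ a rational $d$-form. Let $F'$ be the field obtained by adjoining to $F$ an $m$-th root $u$ of $g$. We put
\[
\omega=u\,\omega_0,\qquad\text{so that}\qquad\omega^{\otimes m}=s .
\]
We choose a smooth variety $Z$ with function field $F'$ which is projective over $Y$. We denote by $\rho\colon Z\to X$ the resulting generically finite morphism.

Every derivation of $F$ extends uniquely to $F'$. We may therefore regard polyvector fields on $X$ as rational polyvector fields on $Z$.

\begin{lemma}\label{l-klt}
Let $\eta$ be a rational $d$-form on $Z$. Suppose that $\eta^{\otimes m}$ is the pull-back of a section $\sigma$ of $\cO_Y(mK_Y+(m-1)D)$. Then $\eta$ is regular on $Z$.
\end{lemma}

\begin{proof}
We may assume $\eta\neq0$. Let $G\subset Z$ be a prime divisor. The restriction of $\ord_G$ to $F$ equals $e\cdot\ord_E$, where $e\geq1$ and $E$ is a prime divisor on some smooth model over $Y$. The ramification formula gives
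\[
\ord_G\eta+1=e\Big(\frac1m\ord_E\sigma+1\Big).
\]
The divisor $\dv_Y\sigma+m\Delta$ is effective. By the definition of discrepancies it follows that
\[
\ord_E\sigma\geq m\,a(E;Y,\Delta)>-m .
\]
Hence the integer $\ord_G\eta$ is greater than $-1$.
\end{proof}

\section{Extension criteria for differential forms}\label{s-ext}

\subsection{The criterion for a resolution}

We recall \cite[Theorem 1.1]{KS}.

\begin{theorem}[Kebekus--Schnell]\label{t-ks}
Let $M$ be a reduced complex space of pure dimension $d$, and let $\widetilde M\to M$ be a resolution. A holomorphic $j$-form $\beta$ on $M_\reg$ extends to $\widetilde M$ if and only if the following holds. For all local K\"ahler forms $\alpha$ and $\alpha'$ on $M$, of degrees $d-j$ and $d-j-1$, the $d$-forms $\beta\wedge\alpha$ and $\dd\beta\wedge\alpha'$ extend to $\widetilde M$.
\end{theorem}

Whether a form extends does not depend on the resolution. It is important for us that $M$ is not required to be normal.

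\subsection{The criterion for a generically finite morphism}

Let $\rho\colon Z\to X$ be a projective, surjective and generically finite morphism, with $Z$ smooth and $X$ affine. We call a prime divisor of $Z$ \emph{contracted} if its image has codimension at least $2$ in $X$. We need to know that it is enough to test the criterion on forms coming from $X$.

\begin{lemma}\label{l-ks}
Let $\beta$ be a rational $(d-k)$-form on $Z$, with $k\geq1$, whose poles lie on contracted divisors only. Suppose that
\[
\beta\wedge\dd f_1\wedge\cdots\wedge\dd f_k\qquad\text{and}\qquad
\dd\beta\wedge\dd f_1\wedge\cdots\wedge\dd f_{k-1}
\]
are regular on $Z$ for all $f_1,\dots,f_k\in\cO(X)$. Then $\beta$ is regular on $Z$.
\end{lemma}

\begin{proof}
The algebra $\cO(Z)$ is finite over $\cO(X)$, and its field of fractions is $\C(Z)$. We choose $z\in\cO(Z)$ which generates $\C(Z)$ over $\C(X)$. We also choose a non-zero $h\in\cO(X)$ which vanishes on the images of the polar divisors of $\beta$. After replacing $z$ by $h^Nz$ with $N$ large, the forms $\beta\wedge\dd z$ and $\dd\beta\wedge\dd z$ are regular on $Z$.

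Let $M=\Spec\cO(X)[z]$. Then $M\to X$ is finite, and $Z\to M$ is projective and birational. A prime divisor of $M_\reg$ corresponds to a prime divisor of $Z$ which is not contracted. Therefore $\beta$ is regular on $M_\reg$.

The K\"ahler forms on $M$ are generated over $\cO_M$ by exterior products of $\dd z$ and of forms $\dd f$ with $f\in\cO(X)$. The same holds for the associated complex space. The products which do not contain $\dd z$ satisfy the conditions of Theorem~\ref{t-ks} by hypothesis. Those which contain $\dd z$ satisfy them by the choice of $z$. So $\beta$ extends holomorphically to $Z$. Being rational, it is regular.
\end{proof}

\section[Compatibility between the actions of polyvector fields]{Compatibility between the actions of polyvector fields\\ on a variety and on its minimal model}\label{s-cap}

We now prove Theorems~\ref{t-lift} and~\ref{t-main}. The first of them is local on $X$. So in Subsections~\ref{ss-1} and~\ref{ss-2} we take $X$ affine, and we keep the notation of Subsection~\ref{ss-root}.

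We shall show that $\tau\cap\omega$ is regular on $Z$ for every polyvector field $\tau$ on $X$. Vector fields and polyvector fields of higher degree require different arguments, and we treat them in turn. Two remarks apply to both cases.

First, \emph{the poles of $\tau\cap\omega$ lie on contracted divisors}. Indeed, at the generic point of a prime divisor of $X$, the variety $X$ is smooth and $p$ is an isomorphism. There we may write $\omega=u'\,\mathrm{vol}$, where $\mathrm{vol}$ is a local volume form on $X$ and $(u')^m$ is regular. Then $u'$ is regular along the divisors of $Z$ above this point, and so is $\tau\cap\omega=u'\,(\tau\cap\mathrm{vol})$.

Second, $\dd f\wedge\omega=0$ for every function $f$, because $\omega$ has top degree. Hence
\begin{equation}\label{e-cap}
(\tau\cap\omega)\wedge\dd f=\pm(\iota_{\dd f}\tau)\cap\omega ,
\end{equation}
where $\iota_{\dd f}\tau$ is obtained by inserting $f$ as the first argument of $\tau$. The sign depends only on the degrees.

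\subsection{The action of vector fields}\label{ss-1}

\begin{proposition}\label{p-vec}
For every $v\in\Tp^1(X)$, the forms $\omega$, $\Lie_v\omega$ and $v\cap\omega$ are regular on $Z$.
\end{proposition}

\begin{proof}
For $\omega$ we apply Lemma~\ref{l-klt} with $\sigma=s$.

By Proposition~\ref{p-mm}, $iii)$, the field $v$ is regular on $Y$. Hence $\Lie_vs$ is a section of $mK_Y$ over $Y_\reg$, and therefore over $Y$. Differentiating $\omega^{\otimes m}=s$, we obtain
\[
\Lie_v\omega=\frac{\Lie_vs}{ms}\,\omega,\qquad\text{whence}\qquad
(\Lie_v\omega)^{\otimes m}=\frac{(\Lie_vs)^m}{m^m\,s^{m-1}} .
\]
The right-hand side is a section of $mK_Y+(m-1)D$. So $\Lie_v\omega$ is regular by Lemma~\ref{l-klt}.

Finally, let $\beta=v\cap\omega$. By \eqref{e-cap} we have $\beta\wedge\dd f=\pm v(f)\,\omega$ for $f\in\cO(X)$. By Cartan's formula we have $\dd\beta=\Lie_v\omega$. Both forms are regular, and Lemma~\ref{l-ks} with $k=1$ shows that $\beta$ is regular.
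\end{proof}

\subsection{The action of polyvector fields of higher degree}\label{ss-2}

\begin{proposition}\label{p-poly}
For every $k\geq1$ and every $\tau\in\Tp^k(X)$, the form $\tau\cap\omega$ is regular on $Z$.
\end{proposition}

\begin{proof}
We argue by induction on $k$. The case $k=1$ is Proposition~\ref{p-vec}. Let $k\geq2$, and put $\beta=\tau\cap\omega$.

For $f\in\cO(X)$ we have $\iota_{\dd f}\tau\in\Tp^{k-1}(X)$. By \eqref{e-cap} and the induction hypothesis, $\beta\wedge\dd f$ is regular on $Z$. Then so is its differential, which is $\dd\beta\wedge\dd f$.

Since $k\geq2$, each of the two test forms in Lemma~\ref{l-ks} contains the factor $\dd f_1$. It is thus the product of $\beta\wedge\dd f_1$, or of $\dd\beta\wedge\dd f_1$, with a regular form. The lemma shows that $\beta$ is regular.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-lift}]
For $k=0$ the statement is $p_*\cO_Y=\cO_X$. Let $k\geq1$ and $\tau\in\Tp^k(X)$. It suffices to show that $\tau$ is regular at the generic point of every $p$-exceptional prime divisor $E\subset Y$.

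At this point $Y$ is smooth, and $s$ does not vanish, by the choice of $D$. So $F'$ is obtained by extracting an $m$-th root of a unit, and it is unramified over $E$. Let $G\subset Z$ be a prime divisor which dominates $E$. At the generic point of $G$ the morphism $Z\to Y$ is \'etale, and $\omega$ is a volume form. Contraction with $\omega$ is then an isomorphism between regular $k$-vector fields and regular $(d-k)$-forms at this point.

By Proposition~\ref{p-poly}, $\tau$ is regular along $G$, and hence along $E$. The identity in the statement holds because $\widetilde\tau$ and $\tau$ are the same rational polyvector field. For the same reason the Jacobi identity passes from $\tau$ to $\widetilde\tau$.
\end{proof}

\subsection{The quantization}

\begin{proof}[Proof of Theorem~\ref{t-main}]
By Theorem~\ref{t-lift}, the Poisson structure lifts to $Y$. The index-one covers of Subsection~\ref{ss-stack} are normal, and they are \'etale over $Y$ in codimension $1$. So the Poisson structure lifts further to $\cY$. By Lemma~\ref{l-lci} and Theorem~\ref{t-pr}, the open substack $\cY^\circ$ has an algebroid quantization $(\mathfrak A_k)_{k\geq1}$.

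Let $U\subset X$ be an affine open subset. We denote by $Y_U$ and $\cY_U^\circ$ its preimages in $Y$ and $\cY^\circ$. We claim that
\begin{equation}\label{e-coh}
H^0(\cY_U^\circ,\cO)=\cO(U),\qquad H^1(\cY_U^\circ,\cO)=H^2(\cY_U^\circ,\cO)=0 .
\end{equation}
In characteristic zero, the structure sheaves of a separated Deligne--Mumford stack and of its coarse space have the same cohomology. So the groups in \eqref{e-coh} are the groups $H^i(Y_U\setminus W,\cO)$.

Since $Y$ is Cohen--Macaulay and $W$ has codimension at least $4$, the local cohomology $H^i_{W}(Y_U,\cO)$ vanishes for $i\leq3$. Hence
\[
H^i(Y_U\setminus W,\cO)=H^i(Y_U,\cO)\qquad\text{for }i\leq2 .
\]
The claim now follows from Proposition~\ref{p-mm}, $iv)$, and from \eqref{e-van}.

We start from the object $L_1=\cO$ of $\mathfrak A_1$ over $\cY_U^\circ$. The local lifts to $\mathfrak A_{k+1}$ of an object $L_k$ of $\mathfrak A_k$ form a gerbe banded by $\cO$. The obstruction to a global lift therefore lies in $H^2(\cY_U^\circ,\cO)$, and the isomorphism classes of global lifts form a torsor under $H^1(\cY_U^\circ,\cO)$. By \eqref{e-coh}, we obtain a compatible sequence of objects $L_k$, each of them unique up to isomorphism.

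The sheaves of algebras $\mathcal A_k=\mathcal End(L_k)$ fit into exact sequences
\[
0\longrightarrow\cO\xrightarrow{\ \hbar^k\ }\mathcal A_{k+1}\longrightarrow\mathcal A_k\longrightarrow0 .
\]
By \eqref{e-coh}, these sequences remain exact on global sections. Hence
\[
A(U)=\varprojlim_k\,\Gamma(\cY_U^\circ,\mathcal A_k)
\]
is flat and complete over $\C[\![\hbar]\!]$, and $A(U)/\hbar A(U)=\cO(U)$. Its commutator induces the bracket of $\cY^\circ_U$, which restricts to the given bracket on $\cO(U)$. Taking $U=X$ proves $i)$.

For $ii)$, we attach to an arbitrary open subset $U\subset X$ the category of those objects of $\mathfrak A_k$ over $\cY^\circ_U$ whose reduction is the pull-back of a line bundle on $U$. These categories form a stack on $X$. We have just seen that it has objects locally, and that any two objects are locally isomorphic. The endomorphisms of an object form a flat deformation of $\cO_X$ with the required bracket.
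\end{proof}

\section{Mathieu's counterexample revisited}\label{s-ex}

Let $\mg=\mathfrak{sl}_2\oplus\mathfrak{sl}_2$. We endow the symmetric algebra $\mathrm S(\mg)$ with its linear Poisson bracket. We denote by $\mathfrak m$ the ideal generated by $\mg$, and we consider the Poisson algebra
\[
P=\mathrm S(\mg)/\mathfrak m^2=\C\oplus\mg,
\]
which has dimension $7$. The following lemma is an instance of the observation of \cite{Ma}. We recall the argument.

\begin{lemma}\label{l-ma}
The Poisson algebra $P$ has no quantization.
\end{lemma}

\begin{proof}
Let $P_\hbar$ be a quantization. The quotient $P_\hbar/\C[\![\hbar]\!]1$, with the bracket $\hbar^{-1}[\ ,\ ]$, is a deformation of $\mg$. So its Killing form is non-degenerate.

Let $\mathbb K$ be an algebraic closure of $\C(\!(\hbar)\!)$, and let $\Pi=P_\hbar\otimes_{\C[\![\hbar]\!]}\mathbb K$. Then $\Pi/\mathbb K1$ is a semisimple Lie algebra. The Jacobson radical of $\Pi$ and the centre of $\Pi$ map to nilpotent ideals of this Lie algebra. Hence the radical is zero and the centre is $\mathbb K$. So $\Pi$ is a matrix algebra, which is impossible because $7$ is not a square.
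\end{proof}

Let $S=\mathrm S(\mg)[t]$, where $t$ is Poisson central. Evaluation at $t=0$ and at $t=1$ gives two surjective Poisson morphisms $e_0,e_1\colon S\to P$. They are supported at two points $z_0$, $z_1$ of $\Spec S=\C^7$. We define
\[
R=\{f\in S:\ e_0(f)=e_1(f)\}.
\]
This is a Poisson subalgebra of $S$, and hence an integral domain. It contains the ideal $\ker e_0\cap\ker e_1$ of $S$, which has finite codimension. So $S$ is finite over $R$, and $R$ is finitely generated by the Artin--Tate lemma.

The morphism $\Spec S\to\Spec R$ is the normalization. It sends $z_0$ and $z_1$ to the same point $x$, and it is an isomorphism elsewhere. Moreover, $e_0-e_1$ identifies the vector space $S/R$ with $P$.

Theorem~\ref{t-ex} is now a consequence of Lemma~\ref{l-ma} and of the following proposition.

\begin{proposition}
If $R$ has a quantization, then so has $P$.
\end{proposition}

\begin{proof}
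Let $B$ be a quantization of $R$, and put $B_k=B/\hbar^kB$. We first quantize $S$, and then recover $P$ from the inclusion of one quantization in the other.

The algebra $B_k$ is commutative modulo the nilpotent central element $\hbar$. So the powers of any of its elements satisfy the Ore conditions, and $B_k$ localizes to a sheaf $\mathcal B_k$ on $\Spec R$. This sheaf is a flat deformation of $\cO$. Consider
\[
U=\Spec R\setminus\{x\}=\C^7\setminus\{z_0,z_1\}.
\]
We have $H^0(U,\cO)=S$ and $H^1(U,\cO)=0$. Hence the algebras $A_k=\Gamma(U,\mathcal B_k)$ are the truncations of a quantization $A$ of $S$. The restriction map $B_k\to A_k$ reduces modulo $\hbar$ to the inclusion $R\subset S$. Therefore it is injective, and $A_k/B_k$ is free of rank $7$ over $\C[\hbar]/(\hbar^k)$.

Let $\mathfrak n\subset B_k$ be the preimage of the ideal of $x$. Let $\mathfrak M\subset A_k$ be the preimage of the ideal of $\{z_0,z_1\}$. We claim that $\mathfrak M^N\subset B_k$ for $N$ large.

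The left $B_k$-module $A_k/B_k$ has finite length and is supported at $x$. So $\mathfrak n^aA_k\subset B_k$ for some $a$. The right $A_k$-module $A_k/\mathfrak n^aA_k$ has finite length and is supported at $z_0$ and $z_1$, since this is true modulo $\hbar$. It is therefore annihilated by a power $\mathfrak M^N$. Thus $\mathfrak M^N\subset\mathfrak n^aA_k\subset B_k$, as claimed.

The algebra $\Lambda=A_k/\mathfrak M^N$ contains two complementary idempotents $\epsilon_0$ and $\epsilon_1$, corresponding to $z_0$ and $z_1$. Since $\Lambda/\hbar\Lambda$ is commutative, we have $\epsilon_0\Lambda\epsilon_1=\hbar\,\epsilon_0\Lambda\epsilon_1$. So this space is zero, and likewise $\epsilon_1\Lambda\epsilon_0=0$. Hence $\Lambda$ is a product of algebras $\Lambda_0\times\Lambda_1$.

Let $\overline B=B_k/\mathfrak M^N\subset\Lambda$. By the Chinese remainder theorem, an element of $R$ can have any prescribed finite jet at one of the two points $z_i$. By Nakayama's lemma, both projections $\overline B\to\Lambda_i$ are then surjective. It follows that
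\[
J=\{a\in\Lambda_0:\ (a,0)\in\overline B\}
\]
is a two-sided ideal of $\Lambda_0$. It also follows that $a\mapsto(a,0)$ induces an isomorphism of $\C[\hbar]/(\hbar^k)$-modules
\[
P_k:=\Lambda_0/J\ \xrightarrow{\ \sim\ }\ \Lambda/\overline B=A_k/B_k .
\]

Thus $P_k$ is a quotient algebra of $A_k$ which is free of rank $7$. Modulo $\hbar$, the projection $A_k\to P_k$ is the morphism $e_0\colon S\to P$. The construction does not depend on $N$, and it is compatible with decreasing $k$. So $\varprojlim P_k$ is a quantization of $P$.
\end{proof}

\section{Conclusion}

We have quantized all affine Poisson varieties with rational singularities, and we have shown that some Poisson domains cannot be quantized. The rationality of the singularities enters only at the last step, through \eqref{e-coh}. Theorem~\ref{t-lift} and the algebroid on $\cY^\circ$ are available for every normal Poisson variety. The only possible obstructions to descending this algebroid lie in $R^2r_*\cO_{\widetilde X}$ and $R^1r_*\cO_{\widetilde X}$.

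Two questions are left open. The algebra of Section~\ref{s-ex} is not normal, and we do not know whether a normal Poisson domain can fail to have a quantization. We have also proved only the existence of quantizations. It remains to be seen in what form the Duflo isomorphisms on invariants and coinvariants of \cite{K,CR} hold for them.

\end{document}
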